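\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\tv}{\mathrm{TV}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\gap}{gap}

\begin{document}

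\title[The lattice free field above a hard wall]{Cutoff for the lattice free field above a hard wall,\\ and the Liouville equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A random surface conditioned to stay above a hard wall is pushed far from it, and for integer-valued surfaces this entropic repulsion can slow the dynamics exponentially. We determine its effect on the heat-bath Glauber dynamics of the discrete Gaussian free field, on a box of side $n$ in $\Z^d$, for every $d\ge2$. From initial heights at most $n$, the dynamics exhibits cutoff at time
\[
\Big(\frac2{\pi^2}+\frac{d(d-2)}{\mu_d}\Big)n^2\log n .
\]
Here $\mu_d$ is the ground state energy of $-\Delta+e^{-v}$ on the unit cube, where $v$ solves the Liouville equation $-\Delta v=e^{-v}$ with boundary value $-\infty$. The wall thus leaves the cutoff time unchanged in two dimensions and accelerates mixing in higher dimensions. For $d\ge3$ we also find the asymptotics of the spectral gap, compute the repulsion height up to an error $o(1/\sqrt{\log n})$, and prove that the scaling limit of the conditioned field is a massive free field with squared mass $e^{-v}$.
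\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An interface lying on an impenetrable substrate has no room to fluctuate downwards, and it responds by moving away from the substrate. This effect, called \emph{entropic repulsion}, is a basic mechanism in the theory of wetting, and its rigorous study goes back to \cite{BEF,LM}. The standard model is the discrete Gaussian free field (DGFF) on a box of side $n$, conditioned to be nonnegative. The conditioning lifts the field to a height of order $\log n$ in two dimensions, and of order $\sqrt{\log n}$ in higher dimensions.

Much less is known about how a wall affects the convergence to equilibrium, and the known examples point in different directions. For a lattice path, the wall does not change the mixing time to leading order \cite{CMT,Yang}. For the low-temperature solid-on-solid surface in two dimensions, it makes the mixing time exponentially large \cite{CLMST}. Ganguly and Gheissari \cite{GG} proved that the Glauber dynamics of the unconstrained DGFF in two dimensions exhibits cutoff at time $\frac2{\pi^2}n^2\log n$. They raised the question of what happens in the presence of a hard floor.

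We answer this question in every dimension $d\ge2$. When $d\ge3$ a third behavior appears. The surface touches the wall at a density of sites of order only $n^{-2}$, but these contacts give the field an effective mass, which is exactly as strong as the Laplacian at the scale of the box. The dynamics therefore relaxes at two different exponential rates, one after the other, and both enter the cutoff time. The mass varies over the box and is found by solving a nonlinear elliptic equation. Identifying it requires a description of the equilibrium measure that is considerably finer than the classical one.

\subsection{Main results}
Let $\Lambda=\{1,\dots,n-1\}^d$, and extend functions on $\Lambda$ by zero to $\Z^d$. Write $Ph(x)=\frac1{2d}\sum_{y\sim x}h(y)$. The DGFF above a hard wall is the probability measure $\pi=\pi_n$ on $[0,\infty)^\Lambda$ with density proportional to
\[
\exp\Big(-\frac1{4d}\sum_{\{x,y\}:\,x\sim y}(h(x)-h(y))^2\Big)=\exp\Big(-\frac12\langle h,(I-P)h\rangle\Big).
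\]
In the Glauber dynamics, each $x\in\Lambda$ is updated at rate one. The new value of $h(x)$ is a Gaussian with mean $Ph(x)$ and variance one, conditioned to be nonnegative. Let $T_t$ be the semigroup, and let $\gap_n$ be its spectral gap in $L^2(\pi)$. As in \cite{GG}, we consider initial heights at most $n$ and set
\[
d_n(t)=\sup_{h\in[0,n]^\Lambda}\|T_t(h,\cdot)-\pi\|_\tv .
\]

Let $Q=(0,1)^d$. There is a unique $v\in C^2(Q)$ such that
\begin{equation}\label{eq:liouville}
-\Delta v=e^{-v}\ \text{ in }Q,\qquad v(y)\to-\infty\ \text{ as }y\to\partial Q
\end{equation}
(see Fact~\ref{fact:pde}). Put $V=e^{-v}$ and $\cA=-\Delta+V$, with Dirichlet boundary conditions. The lowest eigenvalue of $\cA$ is
\[
\mu=\mu_d=\inf\Big\{\int_Q\big(|\nabla\psi|^2+V\psi^2\big):\ \psi\in C_c^\infty(Q),\ \int_Q\psi^2=1\Big\}.
\]

\begin{theorem}\label{thm:cutoff}
For every $d\ge2$, the Glauber dynamics of the DGFF above a hard wall exhibits cutoff at
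\[
t_\star=\Big(\frac2{\pi^2}+\frac{d(d-2)}{\mu_d}\Big)n^2\log n .
\]
That is, $d_n((1-\epsilon)t_\star)\to1$ and $d_n((1+\epsilon)t_\star)\to0$ for every $\epsilon\in(0,1)$. When $d=2$, the cutoff window is $O(n^2\log\log n)$.
\end{theorem}

\begin{remark}
Replacing $\mu_d$ by $d\pi^2$, the lowest eigenvalue of $-\Delta$ on $Q$, gives $\frac d{\pi^2}n^2\log n$. This is the mixing time of the unconstrained field, as proved in \cite{GG} for $d=2$ and predicted there for $d\ge3$; see also \cite{Bri}. Fact~\ref{fact:pde} shows that $\mu_d\ge(d+3)\pi^2$, so $t_\star$ is strictly smaller whenever $d\ge3$.
\end{remark}

\begin{theorem}\label{thm:gap}
For every $d\ge3$, we have $\gap_n=(\mu_d+o(1))/(2dn^2)$.
\end{theorem}

Both theorems rest on the following description of equilibrium. For $d\ge3$, let $\gamma$ be the expected number of visits to the origin by simple random walk on $\Z^d$. Define
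\begin{equation}\label{eq:H}
\rho(s)=\frac{e^{-s^2/2\gamma}}{\sqrt{2\pi\gamma}},\qquad\text{and let $H=H_n$ be the larger root of}\quad \frac H\gamma\,\rho(H)=\frac1{2dn^2}.
\end{equation}
Thus $H^2=4\gamma\log n+\gamma\log\log n+\gamma\log\frac{8d^2}{\pi\gamma^2}+o(1)$.

\begin{theorem}\label{thm:eq}
Let $d\ge3$ and $h\sim\pi_n$.
\begin{enumerate}
\item[(a)] Uniformly for $x/n$ in compact subsets of $Q$,
\[
\E h(x)=H_n+\frac\gamma{H_n}\big(v(x/n)+o(1)\big).
\]
\item[(b)] For every $f\in C_c^\infty(Q)$, the random variable
\[
X_n(f)=\frac1{\sqrt{2dn^{d+2}}}\sum_{x\in\Lambda}f(x/n)\big(h(x)-\E h(x)\big)
\]
converges in law to a centered Gaussian with variance $\int_Qf\,\cA^{-1}f$. Its variance converges to the same value.
\end{enumerate}
\end{theorem}

\subsection{Related work}
For $d\ge3$, the leading term $\sqrt{4\gamma\log n}$ of the repulsion height is due to Bolthausen, Deuschel and Zeitouni \cite{BDZ}, and to Deuschel \cite{Deu} for zero boundary conditions. The two-dimensional analogue is in \cite{BDG}. Deuschel and Giacomin \cite{DG} showed that, locally, the recentered field converges to the unconstrained one. Theorem~\ref{thm:eq}(b) shows that the wall nevertheless remains visible at the macroscopic scale. Sharp results under a hard wall are available on trees \cite{FHL}. We are not aware of earlier versions of Theorem~\ref{thm:eq} on $\Z^d$.

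On the dynamical side, \cite{FFNV,DN} estimate how fast a surface in infinite volume rises away from a wall. For interfaces over a segment, the order of the mixing time was found by Wilson \cite{Wil}, and cutoff was proved in \cite{Lac,CLL}, and in \cite{Yang} with a wall. In higher dimension, the results of \cite{GG} and the mixing profile of Bristiel \cite{Bri} for $d\ge3$ concern the unconstrained field. There, the process is Gaussian given the update times, and its mean evolves linearly. The wall destroys both properties. General criteria based on curvature, such as \cite{PS}, establish cutoff for many processes but do not locate it.

\subsection{Idea of the proof}

\subsubsection{Convexity}
Under the quantile coupling, the updated height is an increasing, $1$-Lipschitz and \emph{convex} function of the average of its neighbors. The first two properties bound discrepancies by the survival probability of the backwards-in-time random walk of \cite{GG} (see also \cite{FN}). Convexity is a pathwise inequality of GHS type (cf.\ \cite{EMN}). It lets us control perturbations of size $n^{-(d-2)/2}$ through perturbations of size $1/H$, and the latter only require a law of large numbers.

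\subsubsection{The Liouville equation}
The mean height $m$ satisfies $(I-P)m=\varrho$, where $\varrho(x)$ is the density of $h(x)$ at zero. We show that $\varrho\approx\rho(m)$. The upper bound holds everywhere, and the lower bound holds wherever $m$ is touched from below by a slowly varying function. This is exactly what the maximum principle needs. Substituting $m=H+\frac\gamma Hv$ gives \eqref{eq:liouville}, and adding a small external field gives the linearized operator $\cA$.

\subsubsection{The two rates}
The discrepancy from equilibrium first falls from $n$ to $1/\log n$ at the rate of the free dynamics. We then compare it with the difference between two \emph{stationary} dynamics, one of which feels an external field shaped like the ground state of $\cA$. This difference is a supersolution, and it forces decay at rate $\mu/(2dn^2)$. Once the discrepancy is below $n^{-(d-2)/2}$, we remove it by a coupling by change of measure, an idea borrowed from diffusions \cite{ATW}. The lower bound uses a linear statistic, as in \cite{Wil}. Its mean is bounded below using convexity and the spectral theorem.

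\subsection{Related questions}
Our proofs of Theorems~\ref{thm:gap} and~\ref{thm:eq} use transience, and their analogues for $d=2$ remain open. For $d\ge3$ we do not determine the cutoff window or profile. It would also be interesting to know whether the dynamics started flat on the wall has cutoff at the second term of $t_\star$.

\medskip
\noindent\textbf{Notation.} Constants $c,C$ do not depend on $n$, and $n$ is always large. An event holds \emph{with overwhelming probability} (w.o.p.) if its probability is at least $1-e^{-n^c}$. We write
\[
\lambda_\one=1-\cos(\pi/n)=\frac{\pi^2}{2n^2}+O(n^{-4}),\qquad \tau=2dn^2,\qquad \alpha=\gamma/H .
\]
For finite $A\subset\Z^d$, $P_A$ is the restriction of $P$ to $A$, and $G_A=(I-P_A)^{-1}$. We ignore integer parts. Standard facts are collected in Appendix~\ref{sec:app}.

\section{A convex representation of the dynamics}

\subsection{Formal definition of the dynamics}
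Let $\Phi$ be the standard normal distribution function, and let $r=\Phi'/\Phi$. Then
\[
\frac1{r(a)}=\int_0^\infty e^{as-s^2/2}\,ds ,
\]
so $r$ is decreasing and $1/r$ is convex. The law $p_a$ of $N(a,1)$ conditioned to be nonnegative has density $r(a)e^{as-s^2/2}$ on $[0,\infty)$. Its mean is $a+r(a)$ and its variance is $1+r'(a)\le1$. Since these laws form an exponential family, the variance bound gives
\begin{equation}\label{eq:KL}
\mathrm{KL}(p_{a'}\,|\,p_a)\le(a-a')^2/2 .
\end{equation}
If $u$ is uniform on $(0,1)$, then $F_u(a):=a-\Phi^{-1}(u\Phi(a))$ has law $p_a$.

\begin{lemma}\label{lem:F}
For each $u\in(0,1)$, the function $F_u$ is increasing, $1$-Lipschitz and convex, and $F_u(a)\ge a-\Phi^{-1}(u)$. The function $r$ is convex.
\end{lemma}

\begin{proof}
Let $b(a)=\Phi^{-1}(u\Phi(a))$, so that $b<a$ and $b\le\Phi^{-1}(u)$. Differentiating $\log\Phi(b)=\log u+\log\Phi(a)$ gives $b'=r(a)/r(b)\in(0,1)$. Moreover,
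\[
(\log b')'=r(a)\big[(1/r)'(b)-(1/r)'(a)\big]\le0 ,
\]
so $b$ is concave. This proves the claims about $F_u=a-b$. Finally, $r(a)=\int_0^1F_u(a)\,du-a$ is convex.
\end{proof}

We will need general domains and external fields. For finite $A\subset\Z^d$ and $g\in\R^A$, let $\pi_{A,g}$ be the probability measure on $[0,\infty)^A$ with density proportional to $\exp(-\frac12\langle h,(I-P)h\rangle+\langle g,h\rangle)$.

\begin{definition}\label{def:dyn}
Give each site of $\Z^d$ a rate-one Poisson clock, and give each ring an independent uniform mark. In the dynamics with field $g$, a ring at $x\in A$ with mark $u$ replaces $h(x)$ by $F_u(Ph(x)+g(x))$.
\end{definition}

This dynamics is reversible for $\pi_{A,g}$, and the case $A=\Lambda$, $g=0$ is the Glauber dynamics. All processes below use the same rings and marks. By Lemma~\ref{lem:F} and induction over the rings,
\begin{equation}\label{eq:convex}
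h_t(x)\text{ is a nondecreasing convex function of }(h_0,g).
\end{equation}

\subsection{The backwards-in-time random walk}
Given the clocks, start a walk $S$ at $(x,t)$ and run it backwards in time. Each time it meets a ring, it jumps to a uniformly chosen neighbor in $\Z^d$. We write $\mathbf P_{x,t}$ and $\mathbf E_{x,t}$ for its law and expectation given the clocks, and $N_{s,t}$ for its number of jumps between times $t$ and $s$. Set
\[
J_{s,t}f(x)=\mathbf E_{x,t}\big[f(S_s);\ S\text{ stays in }\Lambda\text{ during }[s,t]\big].
\]
Then $J_{s,t}f$ is obtained from $f$ by replacing $f(x)$ with $Pf(x)$ at each ring in $\Lambda\times(s,t]$, and $\E J_{s,t}=e^{-(t-s)(I-P_\Lambda)}$. Since $F_u$ is $1$-Lipschitz, any two copies of the dynamics with the same field satisfy
\begin{equation}\label{eq:contract}
|h_t-h'_t|\le J_{0,t}|h_0-h_0'| .
\end{equation}
The same holds with $A$ in place of $\Lambda$. In particular, the dynamics converges to equilibrium in law and in mean. The next lemma follows \cite[Section 4]{GG}.

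\begin{lemma}\label{lem:walk}
Fix $0\le s\le t\le n^2\log^3n$ and a compact set $K\subset Q$. W.o.p., for all $x\in\Lambda$,
\[
\mathbf P_{x,t}\big(|N_{s,t}-(t-s)|>n^{3/2}\big)\le e^{-\sqrt n},\qquad
c_K\,e^{-\lambda_\one t}\,\one_{\{x/n\in K\}}\le J_{0,t}\one(x)\le Ce^{-\lambda_\one t}.
\]
\end{lemma}

\begin{proof}
Averaged over the clocks, $N_{s,t}$ is Poisson with mean $t-s$. The averaged probability of the first event is thus at most $\exp(-cn/\log^3n)$, and Markov's inequality with a union bound gives the first claim. For almost every realization of the clocks, the successive positions of $S$ form a simple random walk. Hence, up to an error $e^{-\sqrt n}$, the quantity $J_{0,t}\one(x)$ lies between $P_\Lambda^k\one(x)$ at $k=t+n^{3/2}$ and at $k=(t-n^{3/2})_+$. Now apply Fact~\ref{fact:srw}.
\end{proof}

\subsection{Consequences for the equilibrium measure}
Let $m^g(x)$ be the mean of $h(x)$ under $\pi_{A,g}$, and let $\varrho^g(x)$ be the density of $h(x)$ at zero. We call $\varrho^g$ the \emph{contact density}.

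\begin{lemma}\label{lem:eq}
We have $\varrho^g(x)=\pi_{A,g}\big[r(Ph(x)+g(x))\big]$, and
\begin{equation}\label{eq:mean}
(I-P)m^g=g+\varrho^g\quad\text{on }A .
\end{equation}
The map $g\mapsto m^g(x)$ is convex. If $g\le g'$, then $\pi_{A,g'}$ stochastically dominates $\pi_{A,g}$, and
\[
\varrho^{g'}\le\varrho^g,\qquad 0\le m^{g'}-m^g\le G_A(g'-g).
\]
\end{lemma}

\begin{proof}
Given the other heights, $h(x)$ has law $p_a$ with $a=Ph(x)+g(x)$. Averaging its density at zero and its mean gives the first two claims. Convexity and stochastic domination follow from \eqref{eq:convex} by letting $t\to\infty$. Since $r$ is decreasing, $\varrho^{g'}\le\varrho^g$. The last bound then follows from \eqref{eq:mean}.
\end{proof}

We also use the Brascamp--Lieb inequality \cite{BL}. For Lipschitz $\Psi$ and $\nu\in\R^A$, it gives
\begin{equation}\label{eq:BL}
\var_{\pi_{A,g}}(\Psi)\le\pi_{A,g}\big[\langle\nabla\Psi,G_A\nabla\Psi\rangle\big],\qquad
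\pi_{A,g}\big[e^{\langle\nu,h-m^g\rangle}\big]\le e^{\langle\nu,G_A\nu\rangle/2}.
\end{equation}
The second bound is the first one, applied to the fields $g+s\nu$ and integrated twice in $s$.

Finally, for every $d\ge2$ and $s\ge0$,
\begin{equation}\label{eq:max}
\pi\big(\|h\|_\infty>C\log n+s\big)\le e^{-s^2/(C\log n)} .
\end{equation}
Indeed, let $\xi$ be the unconstrained DGFF on $\Lambda$, whose variances are $O(\log n)$, and let $M=C_0\log n$. The field $g=(I-P_\Lambda)M\one$ is nonnegative, and $\pi_{\Lambda,g}$ is the law of $M+\xi$ conditioned to be nonnegative. For large $C_0$ the conditioning has probability at least $1/2$. So \eqref{eq:max} follows from stochastic domination and a union bound.

\section{The height of the repelled field}

In this section and the next two, $d\ge3$. When $A=\Lambda$ and $g=0$ we write $m,\varrho$ for $m^g,\varrho^g$.

\subsection{The contact density}
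For $M>0$, choose $a$ so that $N(a,\gamma)$ conditioned to be nonnegative has mean $M$. Let $\bar\rho(M)$ be the density of this conditioned law at zero. The function $\bar\rho$ is decreasing. As $M\to\infty$ we have $M-a=O(e^{-cM^2})$, and so $\bar\rho(M)/\rho(M)\to1$.

\begin{lemma}\label{lem:contact}
\begin{enumerate}
\item[(a)] For every finite $A$, every $g\in\R^A$ and every $x\in A$, we have $\varrho^g(x)\le\bar\rho(m^g(x))$.
\item[(b)] Let $A=\Lambda$ and $g=0$, and suppose $M=m(x)$ is sufficiently large. If $m(y)\ge M-1$ for all $y\in\Z^d$ with $|y-x|\le M^3$, then $\varrho(x)\ge(1-C/M)\rho(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p$ be the density of $h(x)$, and let $A'=A\setminus\{x\}$ and $\gamma_x=G_A(x,x)\le\gamma$. For $y\in A'$, let $q(y)$ be the probability that simple random walk from $y$ hits $x$ before leaving $A$. Then $q=G_{A'}P(\cdot,x)$ and $Pq(x)=1-1/\gamma_x$.

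Given $h(x)=s$, the field on $A'$ has law $\pi_{A',\,g+sP(\cdot,x)}$. Let $m_s$ and $\varrho_s$ be its mean and contact density. By \eqref{eq:mean}, $m_s=sq+G_{A'}(g+\varrho_s)$. Differentiating the integral that defines $p$, and using the symmetry of $G_{A'}$, we get
\begin{equation}\label{eq:logp}
(\log p)'(s)=-s+g(x)+Pm_s(x)=-\frac s{\gamma_x}+\cR(s),
\end{equation}
where
\[
\cR(s)=g(x)+\sum_{y\in A'}q(y)\big(g(y)+\varrho_s(y)\big).
\]
By Lemma~\ref{lem:eq}, each $\varrho_s(y)$ is nonincreasing in $s$, and hence so is $\cR$.

(a) Let $p_*$ be the conditioned Gaussian density that defines $\bar\rho(m^g(x))$. By \eqref{eq:logp}, $\log(p/p_*)$ is concave. If $p(0)>p_*(0)$, then $\{p>p_*\}$ is a bounded interval $[0,s_0)$, and so $\int(s-s_0)(p-p_*)\,ds<0$. This is impossible, since $p$ and $p_*$ have the same mass and the same mean.

(b) Put $L=M^3$. We first show that
\begin{equation}\label{eq:Rvar}
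\cR(0)-\cR(s)=\sum_{y\in A'}q(y)\big(\varrho_0(y)-\varrho_s(y)\big)\le C(1+s)/L .
\end{equation}
All terms of the sum are nonnegative. On $A'$ we have $(I-P_{A'})(m_s-m_0)=sP(\cdot,x)+\varrho_s-\varrho_0$. The left side has a nonnegative sum over $A'$, because $m_s\ge m_0$. Hence $\sum_y(\varrho_0(y)-\varrho_s(y))\le s$. Since $q(y)\le C/|y-x|$, the terms with $|y-x|>L$ contribute at most $Cs/L$.

Now let $0<|y-x|\le L$. Lemma~\ref{lem:eq} gives $m_s(y)\le m_0(y)+sq(y)$. Averaging over $s$ with density $p$ gives $m(y)\le m_0(y)+Mq(y)$. As $q(y)\le1-1/\gamma$, we find $m_0(y)\ge M/\gamma-1$. By part (a), applied in $A'$, we get $\varrho_0(y)\le e^{-cM^2}$. These terms thus contribute at most $CL^de^{-cM^2}\le C/L$, which proves \eqref{eq:Rvar}.

Next, multiply \eqref{eq:logp} by $p(s)$ and integrate over $[0,\infty)$. This gives $\int\cR\,p=M/\gamma_x-p(0)\le M/\gamma_x$. Together with \eqref{eq:Rvar}, it yields
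\[
0\le\gamma_x\cR(0)\le M+CM/L .
\]
Since $\cR$ is nonincreasing, $p(s)\le p(0)\exp(-s^2/2\gamma_x+\cR(0)s)$. Integrating this inequality,
\[
p(0)\ge\frac1{\sqrt{2\pi\gamma_x}}\exp\Big(-\frac{(M+CM/L)^2}{2\gamma_x}\Big).
\]
The hypothesis forces the ball of radius $L$ around $x$ to lie in $\Lambda$, so $\gamma-C/L\le\gamma_x\le\gamma$. Therefore $p(0)\ge\rho(M)e^{-CM^2/L}$, as required.
\end{proof}

\subsection{Barriers}
For $f\in C(\overline Q)$, define the field $g_f$ and the rescaled height $v_n^f$ by
\[
g_f(x)=\frac\alpha\tau f(x/n),\qquad m^{g_f}(x)=H+\alpha\,v_n^f(x/n),\qquad x\in\Lambda .
\]
The definition \eqref{eq:H} says that $\rho(H)=\alpha/\tau$. Hence
\begin{equation}\label{eq:scale}
\frac\tau\alpha\,\rho(H+\alpha w)=\exp\Big(-w-\frac{\alpha^2w^2}{2\gamma}\Big),\qquad w\in\R .
\end{equation}
For a $C^2$ function $w$, we also have $\tau(I-P)[w(\cdot/n)](x)=-\Delta w(x/n)+o(1)$, locally uniformly.

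Let $Q_\kappa$ be the dilation of $Q$ by a factor $\kappa>0$ about its center $y_0$, and put
\[
v_\kappa(y)=v\big(y_0+(y-y_0)/\kappa\big)+2\log\kappa,\qquad V_\kappa=e^{-v_\kappa}.
\]
Then $v_\kappa$ solves \eqref{eq:liouville} in $Q_\kappa$. It is nondecreasing in $\kappa$, and $v_\kappa\to v$ locally uniformly in $Q$ as $\kappa\to1$.

\begin{lemma}\label{lem:upper}
Let $f\in C(\overline Q)$. Suppose $w$ is $C^2$ in a neighborhood of $\overline Q$ and $-\Delta w\ge e^{-w}+f$ on $\overline Q$. Then $v_n^f\le w+o(1)$, uniformly on $\Lambda/n$.
\end{lemma}

\begin{proof}
Fix $\epsilon>0$ and let $W=H+\alpha(w(\cdot/n)+\epsilon)$, which is positive on $\{0,\dots,n\}^d$. Suppose $m^{g_f}-W$ has a positive maximum over this set. It is attained at some $x\in\Lambda$. By \eqref{eq:mean} and Lemma~\ref{lem:contact}(a),
\[
(I-P)W(x)\le(I-P)m^{g_f}(x)\le g_f(x)+\bar\rho(W(x)).
\]
Multiplying by $\tau/\alpha$ and using \eqref{eq:scale} gives $-\Delta w\le f+e^{-w-\epsilon}+o(1)$ at $x/n$. This is a contradiction for large $n$.
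\end{proof}

\begin{lemma}\label{lem:lower}
On every compact subset of $Q$, the functions $v_n^0$ are bounded below, uniformly in large $n$.
\end{lemma}

\begin{proof}
We begin with a crude bound. By \eqref{eq:mean}, $Pm\le m$. Since $r$ is convex and decreasing, Jensen's inequality gives $(I-P)m=\varrho\ge r(Pm)\ge r(m)$ on $\Lambda$. Let $M_0=\sqrt{\log n}$, and let $x_0$ be at distance at least $\sqrt n$ from $\Z^d\setminus\Lambda$. The function $W_0(x)=M_0(1-|x-x_0|^2/n)$ satisfies $(I-P)W_0=M_0/n<r(M_0)$. At a positive maximum $x$ of $W_0-m$, we would have $x\in\Lambda$ and $m(x)<M_0$. This would give $r(M_0)\le(I-P)m(x)\le(I-P)W_0(x)$, which is false. Hence
\begin{equation}\label{eq:crude}
m(x_0)\ge\sqrt{\log n}\qquad\text{whenever }\dist(x_0,\Z^d\setminus\Lambda)\ge\sqrt n .
\end{equation}

Now take $z\in\Lambda/n$ in the given compact set, and let $R=\frac12\dist(z,\partial Q)$. On the open ball of radius $R$ around $z$, put
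\[
\omega(y)=R^2-|y-z|^2,\qquad w=4\log\omega-C_1,\qquad W=H+\alpha w(\cdot/n),
\]
where $C_1$ is a large constant. We claim that $m\ge W$ on the corresponding lattice ball. This gives $v_n^0(z)\ge8\log R-C_1$ and proves the lemma.

Suppose instead that $W-m$ has a positive maximum at $x$. By \eqref{eq:crude}, $\sqrt{\log n}\le m(x)<W(x)\le H$. Therefore, at $x/n$,
\[
4\log(1/\omega)\le|w|\le\frac{H(H-\sqrt{\log n})}\gamma\le4(1-c)\log n ,
\]
that is, $\omega(x/n)\ge n^{c-1}$. So $\omega(\cdot/n)$ changes by a factor $1+o(1)$ within distance $H^3$ of $x$. For $y$ within this distance, $m(y)\ge m(x)+W(y)-W(x)\ge m(x)-1$. Thus Lemma~\ref{lem:contact}(b) applies, and
\[
(I-P)W(x)\ge(I-P)m(x)\ge\tfrac12\rho(m(x))\ge\tfrac12\rho(W(x)).
\]
The second derivatives of $w$ are $O(\omega^{-2})$, so the left side is at most $C\frac\alpha\tau\omega^{-2}$, with $C$ independent of $C_1$. On the other hand, $\alpha|w|\le H$ at $x/n$, so $\alpha^2w^2/2\gamma\le|w|/2$. By \eqref{eq:scale}, the right side is at least $\frac\alpha{2\tau}e^{|w|/2}=\frac\alpha{2\tau}e^{C_1/2}\omega^{-2}$. This is a contradiction when $C_1$ is large.
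\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eq}(a)]
For $\kappa>1$, Lemma~\ref{lem:upper} gives $v_n^0\le v_\kappa+o(1)$.

For the lower bound, fix $\kappa<1$ and $\epsilon>0$, and let $w=v_\kappa-\epsilon$. Suppose $w-v_n^0$ has a positive maximum over $Q_\kappa\cap(\Lambda/n)$, attained at $x/n$. By Lemma~\ref{lem:lower}, $w(x/n)$ is bounded below. So $x/n$ lies in a fixed compact subset of $Q_\kappa$, on which $w$ is smooth. As in the previous proof, Lemma~\ref{lem:contact}(b) applies at $x$. With \eqref{eq:scale}, it gives $-\Delta w\ge e^{-w}-o(1)$ at $x/n$. But $-\Delta w=e^{-\epsilon}e^{-w}$, a contradiction for large $n$. Hence $v_n^0\ge v_\kappa-\epsilon$ on $Q_\kappa$. Let $\kappa\to1$ and $\epsilon\to0$.
\end{proof}

\section{The response to an external field}

\subsection{Fluctuations}
We first compute how the mean reacts to a very weak field.

\begin{lemma}\label{lem:response}
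Let $\psi\in C_c^\infty(Q)$ and $f=\cA\psi$. As $n\to\infty$ and $s\to0$, at any relative speed,
\[
\frac{v_n^{sf}-v_n^0}s\longrightarrow\psi\qquad\text{uniformly on compact subsets of }Q .
\]
\end{lemma}

\begin{proof}
Let $C_2=\|\psi\|_\infty^2+2$, and let $\epsilon\ne0$ be small, of either sign. For $\kappa>1$, put $w=v_\kappa+\epsilon\psi+C_2\epsilon^2$. Then
\[
-\Delta w-e^{-w}-\epsilon f=V_\kappa\big(1-e^{-\epsilon\psi-C_2\epsilon^2}\big)-\epsilon V\psi .
\]
Off the support of $\psi$, this is positive. On the support, it is at least $\epsilon^2V_\kappa+\epsilon\psi(V_\kappa-V)$, which is positive for $\kappa$ close to $1$. By Lemma~\ref{lem:upper} and Theorem~\ref{thm:eq}(a), letting $\kappa\downarrow1$,
\[
v_n^{\epsilon f}-v_n^0\le\epsilon\psi+C_2\epsilon^2+o(1)\qquad\text{locally uniformly.}
\]
By Lemma~\ref{lem:eq}, $s\mapsto v_n^{sf}(y)$ is convex. So for $0<|s|\le\epsilon$,
\[
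\psi-C_2\epsilon-o(1)\le\frac{v_n^0-v_n^{-\epsilon f}}\epsilon\le\frac{v_n^{sf}-v_n^0}s\le\frac{v_n^{\epsilon f}-v_n^0}\epsilon\le\psi+C_2\epsilon+o(1).
\]
Since $\epsilon>0$ is arbitrarily small, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eq}(b)]
First let $f=\cA\psi$ with $\psi\in C_c^\infty(Q)$. Tilting $\pi$ by $e^{\theta X_n(f)}$ adds the field $g_{sf}$, with $s=\theta\alpha^{-1}\sqrt{\tau/n^d}$. Since $d\ge3$, we have $s\to0$. By Lemma~\ref{lem:response}, uniformly for bounded $\theta\neq0$,
\[
\frac{d}{d\theta}\log\E e^{\theta X_n(f)}=\frac\theta{n^d}\sum_{y\in\Lambda/n}f(y)\,\frac{v_n^{sf}(y)-v_n^0(y)}s\longrightarrow\theta\int_Q\psi\,\cA\psi .
\]
So the moment generating function converges to the Gaussian one, which proves the claim for such $f$.

For general $f$, choose $\psi_k\in C_c^\infty(Q)$ converging to $\cA^{-1}f$ in $H_0^1(Q)$. By Fact~\ref{fact:pde}, $\cA\psi_k\to f$ in $H^{-1}(Q)$. By \eqref{eq:BL} and Fact~\ref{fact:srw},
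\[
\limsup_{n\to\infty}\var X_n(f-\cA\psi_k)\le\|f-\cA\psi_k\|_{H^{-1}}^2\xrightarrow[k\to\infty]{}0 .
\]
The claim follows by approximation in $L^2$.
\end{proof}

\subsection{A field shaped like the ground state}
For the mixing time upper bound, we need a field whose response is controlled up to the boundary.

\begin{proposition}\label{prop:field}
For every $0<\mu'<\mu$, there is a smooth $\psi:\overline Q\to(0,\infty)$ such that the field $g=g_{\mu'\psi}$ satisfies
\[
0\le m^g(x)-m(x)\le\alpha\big(\psi(x/n)+o(1)\big)\qquad\text{uniformly in }x\in\Lambda .
\]
\end{proposition}

\begin{proof}
Choose $\sigma>1$ with $\mu\sigma^{-2}>\mu'$. Let $\phi$ be the positive ground state of $\cA$, and put $\psi(y)=\epsilon\,\phi(y_0+(y-y_0)/\sigma)$. Then $\psi$ is smooth and positive on $\overline Q$, and $(-\Delta+V_\sigma)\psi=\mu\sigma^{-2}\psi$. For $1<\kappa<\sigma$, let $w=v_\kappa+\psi$. Since $V_\kappa\ge V_\sigma$,
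\begin{align*}
-\Delta w-e^{-w}-\mu'\psi&=V_\kappa(1-e^{-\psi})-V_\sigma\psi+(\mu\sigma^{-2}-\mu')\psi\\
&\ge\big(\mu\sigma^{-2}-\mu'-\tfrac12V_\sigma\psi\big)\psi .
\end{align*}
As $V_\sigma$ is bounded on $\overline Q$, we can fix $\epsilon>0$, independent of $\kappa$, so that this is nonnegative. Lemma~\ref{lem:upper} and Theorem~\ref{thm:eq}(a), with $\kappa\downarrow1$, now give the upper bound on compact subsets of $Q$.

Near the boundary, Lemma~\ref{lem:eq} and Fact~\ref{fact:srw} give
\[
0\le m^g(x)-m(x)\le G_\Lambda g(x)\le C\alpha\dist(x/n,\partial Q).
\]
This is at most $\alpha\min_{\overline Q}\psi$ in a fixed neighborhood of $\partial Q$.
\end{proof}

\section{Exponential decay rate of the discrepancy}

Fix $0<\mu'<\mu''<\mu$. Let $\psi$ and $g=g_{\mu''\psi}$ be given by Proposition~\ref{prop:field} for $\mu''$. Let $h^0_t\le h^g_t$ be the stationary dynamics on $\Lambda$ with fields $0$ and $g$, started from a monotone coupling of their equilibria. We set
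\[
D=\frac1{\log n},\qquad \zeta=\frac{\mu'}\tau,\qquad b_t=h^g_t-h^0_t+D\quad\text{on }\Lambda .
\]
The process $b_t$ will serve as a barrier.

\subsection{Regularity of the barrier}
We first show that the walk spreads out enough to average away the equilibrium fluctuations.

\begin{lemma}\label{lem:spread}
Fix $x\in\Lambda$ and $t\ge\sqrt n$, and let $\nu=J_{t-\sqrt n,t}(x,\cdot)$. W.o.p., $\langle\nu,G_\Lambda\nu\rangle\le n^{-1/13}$.
\end{lemma}

\begin{proof}
Let $\nu_s=J_{t-s,t}(x,\cdot)$ and $\cV_s=\langle\nu_s,G_\Lambda\nu_s\rangle$. As $s$ increases, a ring at $y$ replaces $\nu_s$ by $\nu_s-\nu_s(y)(I-P_\Lambda)\one_y$. This decreases $\cV_s$ by exactly $\nu_s(y)^2$. So $\cV$ is nonincreasing, and $\E\int_0^s\|\nu_{s'}\|_2^2\,ds'\le\cV_0\le\gamma$.

Splitting the Green's function at distance $R$ gives $\cV_s\le CR^2\|\nu_s\|_2^2+C/R$. Average this over $[0,s]$, use monotonicity, and take $R=s^{1/3}$. We get $\E\cV_s\le Cs^{-1/3}$. This bound holds for any initial subprobability measure $\nu_0$.

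Now divide $[0,\sqrt n]$ into $n^{1/4}$ intervals of length $n^{1/4}$. By Markov's inequality, each interval ends with $\cV\le n^{-1/13}$ with probability at least $1/2$, conditionally on the previous intervals. As $\cV$ is nonincreasing, the claim fails with probability at most $2^{-n^{1/4}}$.
\end{proof}

\begin{lemma}\label{lem:barrier}
W.o.p., for all $x\in\Lambda$ and $t\in[n,n^3]$, we have $b_t(x)\le1$ and $\zeta Pb_t(x)\le g(x)$.
\end{lemma}

\begin{proof}
Let $\eta_t=h_t^g-h_t^0\ge0$. At a ring at $x$, the new value of $\eta(x)$ is at most $P\eta(x)+g(x)$. Therefore, for $s\le t$,
\begin{equation}\label{eq:sub}
\eta_t(x)\le J_{s,t}\eta_s(x)+\|g\|_\infty\,\mathbf E_{x,t}N_{s,t}.
\end{equation}
Consider chains of $k$ rings at increasing times and successively adjacent sites, starting at a given site, inside a time window of length $\ell$. Their expected number is at most $(2d\ell)^k/k!$. So w.o.p., no backward trajectory from $\Lambda\times[n,n^3]$ makes more than $n^{2/3}$ jumps within time $\sqrt n+1$.

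For an integer $j\in[n,n^3]$, put $s=j-\sqrt n$. The kernel $J_{s,j}$ is independent of $h_s^0\sim\pi$ and of $h^g_s\sim\pi_{\Lambda,g}$. By Lemma~\ref{lem:spread}, the second bound in \eqref{eq:BL}, and a union bound, w.o.p.
\[
J_{s,j}\eta_s\le J_{s,j}(m^g-m)+n^{-1/30}\qquad\text{on }\Lambda,\text{ for all such }j .
\]
For $t\in[j,j+1]$, use $J_{s,t}=J_{j,t}J_{s,j}$ in \eqref{eq:sub}. With Proposition~\ref{prop:field}, this gives
\[
\eta_t(x)\le\max_{|y-x|\le n^{2/3}}(m^g-m)(y)+n^{-1/30}+n^{2/3}\|g\|_\infty\le\alpha\big(\psi(x/n)+o(1)\big).
\]
Since $D=o(\alpha)$, the same bound holds for $b_t(x)$ and $Pb_t(x)$. The lemma follows, because $g=\frac{\alpha\mu''}\tau\psi(\cdot/n)$, $\mu'<\mu''$ and $\min\psi>0$.
\end{proof}

\subsection{The two stages of the decay}
We now let $h_t$ be the Glauber dynamics from an arbitrary initial state.

\begin{proposition}\label{prop:decay}
Let $n\le R\le e^{\log^2n}$, let $t_1=\lambda_\one^{-1}\log(R\log^2n)$, and let $0\le t\le2n^2\log^2n$. If $h_0\in[0,R]^\Lambda$, then w.o.p.
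\[
\|h_{t_1+t}-h^0_{t_1+t}\|_\infty\le Ce^{-\zeta t}.
\]
The constants do not depend on $R$, $t$ or $h_0$.
\end{proposition}

\begin{proof}
Write $\delta_s=|h_s-h_s^0|$. By \eqref{eq:max}, $\delta_0\le R$ w.o.p. Then \eqref{eq:contract} and Lemma~\ref{lem:walk} give $\delta_{t_1}\le D$ w.o.p. We work on this event, on the event of Lemma~\ref{lem:barrier}, and on the event of Lemma~\ref{lem:walk} for the interval $[t_1,t_1+t]$.

At time $t_1$ we have $h\le h^g+D=h^0+b$. This inequality persists afterwards, since $g\ge0$ and $F_u$ is increasing and $1$-Lipschitz.

Consider a ring at $x\in\Lambda$ after time $t_1$, with mark $u$. Using the values just before the ring, define
\[
a=Ph^0(x),\qquad\beta=Pb(x)+g(x),\qquad\theta=\frac{F_u(a+\beta)-F_u(a)}\beta\in(0,1].
\]
We have $Ph(x)\le a+\beta$. By convexity, the chord of $F_u$ between $a$ and $Ph(x)$ has slope in $[0,\theta]$. Hence
\begin{equation}\label{eq:delta}
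\delta^{\rm new}(x)\le\theta\,P\delta(x).
\end{equation}
On the other hand, $a+\beta\le Ph^g(x)+g(x)+D$. By the Lipschitz property and Lemma~\ref{lem:barrier},
\begin{equation}\label{eq:b}
b^{\rm new}(x)=F_u\big(Ph^g(x)+g(x)\big)+D-F_u(a)\ge\theta\beta\ge\theta(1+\zeta)\,Pb(x).
\end{equation}

Now run the backward walk from $(x,t_1+t)$ to time $t_1$, and let $N$ be its number of jumps. Let $\Theta$ be the product of the factors $\theta$ over the rings it meets, with $\Theta=0$ if it leaves $\Lambda$. Iterating \eqref{eq:delta} and \eqref{eq:b} over the rings, and using $\delta_{t_1}\le D\le b_{t_1}$, we obtain
\[
\delta_{t_1+t}(x)\le D\,\mathbf E_{x,t_1+t}[\Theta],\qquad
b_{t_1+t}(x)\ge D\,\mathbf E_{x,t_1+t}\big[\Theta(1+\zeta)^N\big].
\]
Splitting according to whether $N\ge k:=t-n^{3/2}$,
\[
\delta_{t_1+t}(x)\le(1+\zeta)^{-k}\,b_{t_1+t}(x)+\mathbf P_{x,t_1+t}(N<k)\le(1+\zeta)^{-k}+e^{-\sqrt n}.
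\]
This is at most $Ce^{-\zeta t}$, since $\zeta n^{3/2}\to0$, $\zeta^2t\to0$ and $\zeta t=O(\log^2n)$.
\end{proof}

\section{Proof of the mixing time upper bound}

\subsection{Coalescence by a change of measure}
The following lemma holds for all $d\ge2$.

\begin{lemma}\label{lem:coal}
For all $h,h'\in[0,\infty)^\Lambda$,
\[
\|T_{n^2}(h,\cdot)-T_{n^2}(h',\cdot)\|_\tv\le Cn^{(d-2)/2}\|h-h'\|_\infty+e^{-n}.
\]
\end{lemma}

\begin{proof}
Let $k=c_0n^2$ with $c_0$ small, and let $\beta=\|h-h'\|_\infty/k$. Run the dynamics $h'_t$ from $h'$. With the same rings and marks, run a modified process $\tilde h_t$ from $h$, as follows. At a ring at $x$ with mark $u$, let $a=P\tilde h(x)$, and let $\tilde a$ be the point of $[a-\beta,a+\beta]$ closest to $Ph'(x)$. Replace $\tilde h(x)$ by $F_u(\tilde a)$.

After this update, the discrepancy at $x$ is at most $(P|\tilde h-h'|(x)-\beta)_+$. By induction,
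\[
|\tilde h_t(x)-h'_t(x)|\le\beta\,\big(k-N_{\min}(x,t)\big)_+ ,
\]
where $N_{\min}(x,t)$ is the least number of jumps of a backward trajectory from $(x,t)$ to time $0$. For a fixed sequence of directions, the number of jumps is Poisson with mean $t$. A union bound over sites and directions gives
\[
\P(\tilde h_{n^2}\ne h'_{n^2})\le n^d(2d)^k\,\P\big(\mathrm{Poisson}(n^2)<k\big)\le e^{-n}
\]
if $c_0$ is small enough.

It remains to compare $\tilde h$ with the true dynamics from $h$. Condition on the clocks, and consider the sequence of updated values. Since $u\mapsto F_u(\tilde a)$ is injective, the past values of $\tilde h$ determine the past marks, and hence $\tilde a$. Given the past values, the next one has law $p_{\tilde a}$ for the modified process, and law $p_a$ for the true one. By the chain rule and \eqref{eq:KL}, the relative entropy is at most $\beta^2/2$ times the number of rings in $\Lambda\times[0,n^2]$. Its average over the clocks is at most $\beta^2n^{d+2}/2\le Cn^{d-2}\|h-h'\|_\infty^2$. Pinsker's inequality concludes the proof.
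\end{proof}

\subsection{Upper bound on the mixing time}

\begin{proof}[Proof of Theorem~\ref{thm:cutoff}: upper bound]
Let $h^0_t$ be the stationary dynamics. For any initial state $h_0$,
\begin{equation}\label{eq:tv}
\|T_{t+n^2}(h_0,\cdot)-\pi\|_\tv\le\E\|T_{n^2}(h_t,\cdot)-T_{n^2}(h_t^0,\cdot)\|_\tv .
\end{equation}

Let $d=2$ and $h_0\in[0,n]^\Lambda$. By \eqref{eq:max}, \eqref{eq:contract} and Lemma~\ref{lem:walk}, w.o.p.\ $\|h_t-h_t^0\|_\infty\le Cne^{-\lambda_\one t}$ at $t=t_\star+(s-1)n^2$. Lemma~\ref{lem:coal} then gives, for each fixed $s$,
\[
\limsup_{n\to\infty}d_n(t_\star+sn^2)\le Ce^{-\pi^2s/2}.
\]

Let $d\ge3$. Combining \eqref{eq:tv} with Proposition~\ref{prop:decay} and Lemma~\ref{lem:coal}, for $R$, $t_1$ and $t$ as in the proposition,
\begin{equation}\label{eq:main}
\sup_{h\in[0,R]^\Lambda}\|T_{t_1+t+n^2}(h,\cdot)-\pi\|_\tv\le Cn^{(d-2)/2}e^{-\mu't/\tau}.
\end{equation}
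The error terms $e^{-n^c}$ have been absorbed in the right side. Take $R=n$, so that $t_1=(\frac2{\pi^2}+o(1))n^2\log n$, and take
\[
t=\Big(1+\frac\epsilon2\Big)\frac{(d-2)\tau}{2\mu}\log n=\Big(1+\frac\epsilon2\Big)\frac{d(d-2)}\mu\,n^2\log n .
\]
If $\mu'$ is close enough to $\mu$, the right side of \eqref{eq:main} tends to zero. Since $t_1+t+n^2\le(1+\epsilon)t_\star$ and $d_n$ is nonincreasing, the proof is complete.
\end{proof}

\section{The total-variation lower bound and the spectral gap}

\subsection{The first stage}
Let $d\ge2$, start the dynamics from $h_0\equiv n$, and put $t_0=\lambda_\one^{-1}\log(n/\log^3n)$. Let $\xi_t$ be the stationary dynamics of the unconstrained DGFF, in which a ring at $x$ with mark $u$ replaces $\xi(x)$ by $P\xi(x)-\Phi^{-1}(u)$. On the event $\{\xi_0\le n/2\}$, Lemma~\ref{lem:F} gives $h_t\ge\xi_t+\frac n2J_{0,t}\one$ for all $t$. Since $\|\xi_{t_0}\|_\infty=O(\log n)$ with probability $1-o(1)$, Lemma~\ref{lem:walk} shows that for every compact $K\subset Q$,
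\begin{equation}\label{eq:high}
\P\big(h_{t_0}(x)\ge\log^2n\ \text{ for all }x\text{ with }x/n\in K\big)\to1 .
\end{equation}
Comparing with \eqref{eq:max}, we get $d_n(t_0)\to1$. When $d=2$, we have $t_0=t_\star-O(n^2\log\log n)$, so this completes the proof of Theorem~\ref{thm:cutoff} in that case.

\subsection{The second stage}
Let $d\ge3$, and now fix $\mu'>\mu$. Approximating the ground state of $\cA$ in $L^2(Q)$, we find a smooth, compactly supported $f:Q\to[0,1]$ with $\int f\cA^{-1}f>\frac1{\mu'}\int f^2$. Put
\[
\chi(x)=f(x/n),\qquad\ell(h)=\langle\chi,h\rangle .
\]
Then $\|\chi\|_2^2\asymp n^d$. By Theorem~\ref{thm:eq}(b), for large $n$,
\begin{equation}\label{eq:var}
\var_\pi(\ell)\ge\frac\tau{\mu'}\|\chi\|_2^2 .
\end{equation}
The Dirichlet form of the dynamics is $\cE(\Psi,\Psi')=\sum_x\pi[\cov_x(\Psi,\Psi')]$, where $\cov_x$ is the covariance given all heights other than $h(x)$. Since $p_a$ has variance at most one,
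\begin{equation}\label{eq:dir}
\cE(\ell,\ell)\le\|\chi\|_2^2 .
\end{equation}

\begin{lemma}\label{lem:moments}
Let $\tilde h_t$ be the Glauber dynamics started from $h+\chi$, where $h\sim\pi$. For all $t\ge0$,
\[
\E\ell(\tilde h_t)-\pi(\ell)\ge cn^de^{-\mu't/\tau},\qquad\var\ell(\tilde h_t)\le Cn^{d+2}\log^2n .
\]
\end{lemma}

\begin{proof}
Let $\Psi_t=T_t\ell$. By \eqref{eq:convex}, $\Psi_t$ is convex and nondecreasing. By \eqref{eq:contract},
\[
0\le\partial_x\Psi_t\le\chi_t(x),\qquad\text{where }\ \chi_t=e^{-t(I-P_\Lambda)}\chi\ \text{ satisfies }\ \|\chi_t\|_2\le e^{-\lambda_\one t}\|\chi\|_2 .
\]

\emph{The mean.} Identify $p_a$ with its density. For $s\ge0$, we have
\[
\int_s^\infty(s'-a-r(a))\,p_a(s')\,ds'\le\int_s^\infty(s'-a)\,p_a(s')\,ds'=p_a(s).
\]
Integrating by parts, $\pi[\cov_x(\Psi,h(x))]\le\pi[\partial_x\Psi]$ for every nondecreasing Lipschitz $\Psi$. Using also the convexity of $\Psi_t$,
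\[
\E\ell(\tilde h_t)-\pi(\ell)=\pi\big[\Psi_t(h+\chi)-\Psi_t(h)\big]\ge\sum_x\chi(x)\,\pi[\partial_x\Psi_t]\ge\cE(T_t\ell,\ell).
\]
Let $\varsigma$ be the spectral measure of $\ell-\pi(\ell)$ for minus the generator. It has mass $\var_\pi(\ell)$ and first moment $\cE(\ell,\ell)$. By \eqref{eq:BL}, $\var_\pi(\Psi_t)\le\lambda_\one^{-1}e^{-2\lambda_\one t}\|\chi\|_2^2$ for all $t$, so $\varsigma$ is supported on $[\lambda_\one,\infty)$. Jensen's inequality gives
\[
\cE(T_t\ell,\ell)=\int\omega e^{-\omega t}\,\varsigma(d\omega)\ge\lambda_\one\var_\pi(\ell)\exp\Big(-t\,\frac{\cE(\ell,\ell)}{\var_\pi(\ell)}\Big).
\]
By \eqref{eq:var} and \eqref{eq:dir}, this is at least $cn^de^{-\mu't/\tau}$.

\emph{The variance.} The process $M_s=\Psi_{t-s}(\tilde h_s)$, $0\le s\le t$, is a martingale with $M_t=\ell(\tilde h_t)$. By \eqref{eq:BL}, $\var M_0\le\lambda_\one^{-1}\|\chi\|_2^2$. A ring at $x$ at time $s$ changes $M$ by at most $\chi_{t-s}(x)$ times the change in $\tilde h(x)$. Now $0\le\tilde h_s\le h^0_s+1$, where $h^0$ is the stationary dynamics started from $h$. So by \eqref{eq:max}, the change in $\tilde h(x)$ has second moment at most $C\log^2n$. Taking the expectation of the predictable quadratic variation,
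\[
\var M_t\le\frac{\|\chi\|_2^2}{\lambda_\one}+C\log^2n\int_0^t\|\chi_{t-s}\|_2^2\,ds\le Cn^{d+2}\log^2n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cutoff}: lower bound for $d\ge3$]
Start from $h_0\equiv n$. With probability $1-o(1)$, we have $h^0_0\le n$, and then $h_{t_0}\ge h^0_{t_0}$ everywhere. Apply \eqref{eq:high}, with $K$ the support of $f$, together with \eqref{eq:max}. It follows that $h_{t_0}\ge h^0_{t_0}+\chi$ with probability $1-o(1)$. By monotonicity, $h_{t_0+t}$ can therefore be coupled with the process of Lemma~\ref{lem:moments} so that $\ell(h_{t_0+t})\ge\ell(\tilde h_t)$ with probability $1-o(1)$.

Take $t=(1-\frac\epsilon2)\frac{(d-2)\tau}{2\mu}\log n$, and take $\mu'$ close enough to $\mu$. By Lemma~\ref{lem:moments}, $\E\ell(\tilde h_t)-\pi(\ell)\ge2n^{(d+2)/2+c}$ for some $c>0$. Both $\var\ell(\tilde h_t)$ and $\var_\pi(\ell)$ are $O(n^{d+2}\log^2n)$. By Chebyshev's inequality, the event $\{\ell\ge\pi(\ell)+n^{(d+2)/2+c}\}$ has probability $1-o(1)$ for $h_{t_0+t}$, and $o(1)$ under $\pi$. Since $t_0+t\ge(1-\epsilon)t_\star$, we conclude that $d_n((1-\epsilon)t_\star)\to1$.
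\end{proof}

\subsection{The spectral gap}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
By \eqref{eq:var} and \eqref{eq:dir}, $\gap_n\le\mu'/\tau$ for every $\mu'>\mu$ and large $n$.

For the lower bound, fix $0<\mu'<\mu$ and $\epsilon\in(0,1)$. Set
\[
t=n^2\log^2n,\qquad R=e^{\epsilon\log^2n},\qquad\cB=[0,R]^\Lambda .
\]
Let $\Pi$ be the projection onto constants in $L^2(\pi)$, and let $U=T_t-\Pi$. Then $U$ is self-adjoint, $U^2=T_{2t}-\Pi$, and $\|U\|=e^{-t\gap_n}$. We bound $U$ separately on $\cB$ and on its complement.

A self-adjoint operator has $L^2$ norm at most its $L^\infty$ norm, by interpolation. For this $R$ we have $t_1+n^2\le2\epsilon t$, so \eqref{eq:main} gives
\[
\|\one_\cB U\|^2=\|\one_\cB(T_{2t}-\Pi)\one_\cB\|\le2\sup_{h\in\cB}\|T_{2t}(h,\cdot)-\pi\|_\tv\le n^de^{-2(1-\epsilon)\mu't/\tau}.
\]

Next, let $\mathcal W(h)=\|h\|_\infty^k$. By \eqref{eq:contract}, the dynamics from $h$ satisfies
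\[
\|h_t\|_\infty\le\|h_t^0\|_\infty+\|h_0^0\|_\infty+\|J_{0,t}\one\|_\infty\|h\|_\infty .
\]
By \eqref{eq:max} and Lemma~\ref{lem:walk}, $T_t\mathcal W\le C_k(\log^kn+e^{-k\lambda_\one t}\mathcal W)$. If $k$ is a large constant, depending on $\epsilon$, this is at most $e^{-\mu t/\tau}\mathcal W$ on $\cB^c$. Since $T_t$ is reversible, the Schur test with weight $\mathcal W$ gives $\|\one_{\cB^c}T_t\one_{\cB^c}\|\le e^{-\mu t/\tau}$. Also $\|\one_{\cB^c}\Pi\one_{\cB^c}\|=\pi(\cB^c)\le e^{-n}$.

Altogether,
\[
e^{-t\gap_n}\le2\|\one_\cB U\|+\|\one_{\cB^c}U\one_{\cB^c}\|\le n^de^{-(1-\epsilon)\mu't/\tau}.
\]
Since $t/\tau\gg\log n$, we get $\liminf_n\tau\gap_n\ge(1-\epsilon)\mu'$. Let $\epsilon\downarrow0$ and $\mu'\uparrow\mu$.
\end{proof}

\appendix
\section{Standard estimates}\label{sec:app}

\subsection{The Liouville equation}
Solutions with infinite boundary values go back to Keller and Osserman \cite{Kel,Oss}. We include the short argument for the cube.

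\begin{fact}\label{fact:pde}
Problem \eqref{eq:liouville} has a unique solution $v$, and it is smooth. The dilations $v_\kappa$ are nondecreasing in $\kappa$, and
\[
\frac{2\pi^2}{\sin^2(\pi y_1)}\le V(y)\le\frac C{\dist(y,\partial Q)^2}.
\]
The operator $\cA$ is an isomorphism from $H_0^1(Q)$ to $H^{-1}(Q)$. Its lowest eigenvalue $\mu$ has a smooth positive eigenfunction, and $\mu\ge(d+3)\pi^2$.
\end{fact}

\begin{proof}
Since $e^{-v}$ is decreasing in $v$, the maximum principle orders subsolutions and supersolutions. The solutions with boundary value $-k$ thus decrease in $k$. On any ball of center $z$ and radius $R$ contained in $Q$, they lie above the subsolution $2\log((R^2-|y-z|^2)/R)-C$. Their limit is therefore a smooth solution of \eqref{eq:liouville}, and it satisfies the upper bound on $V$.

The maximum principle also shows that $v_\kappa$ is nondecreasing in $\kappa$, and that any other solution lies between $v_\kappa$ and $v_{1/\kappa}$ for $\kappa<1$. This gives uniqueness. Comparison with dilations of the explicit solution $2\log\sin(\pi y_1)-\log(2\pi^2)$ on a slab gives the lower bound on $V$.

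By Hardy's inequality, the quadratic form of $\cA$ is equivalent to the squared norm of $H^1_0(Q)$. The isomorphism and the positive ground state follow by standard arguments. Finally, the operator $-\partial_y^2+2\pi^2/\sin^2(\pi y)$ on $(0,1)$ has the positive eigenfunction $\sin^2(\pi y)$, with eigenvalue $4\pi^2$. Hence $\mu\ge4\pi^2+(d-1)\pi^2$.
\end{proof}

\subsection{Simple random walk}
For $d\ge3$, we have used that the Green's function of $\Z^d$ is at most $C(1+|x-y|)^{2-d}$. We have also used that the probability of ever hitting $x$ from $y\ne x$ is at most $1-1/\gamma$. See \cite{LL} for both.

\begin{fact}\label{fact:srw}
Let $\varphi_\one(x)=\prod_i\sin(\pi x_i/n)$. For all $k\ge0$ and $x\in\Lambda$,
\[
(1-\lambda_\one)^k\varphi_\one(x)\le P_\Lambda^k\one(x)\le C(1-\lambda_\one)^k,\qquad G_\Lambda\one(x)\le dn^2\dist(x/n,\partial Q).
\]
For $f\in C_c^\infty(Q)$, the quantity $(\tau n^d)^{-1}\langle f(\cdot/n),G_\Lambda f(\cdot/n)\rangle$ converges to $\|f\|_{H^{-1}}^2:=\int_Qf(-\Delta)^{-1}f$.
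\end{fact}

\begin{proof}
The function $\varphi_\one\le1$ is the top eigenvector of $P_\Lambda$, with eigenvalue $1-\lambda_\one=\|P_\Lambda\|_{2\to2}$. This gives the lower bound. The upper bound is trivial for $k\le n^2$. For larger $k$, it follows from $\|P_\Lambda^{n^2}\|_{2\to\infty}\le Cn^{-d/2}$. The bound on $G_\Lambda\one$ follows by comparison with $d\,x_i(n-x_i)$. The last claim follows by expanding $f$ in the sine basis.
\end{proof}

\end{document}
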